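\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{construction}[thm]{Construction}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\bias}{bias}

\title{Optimal Pseudorandom Generators for Low-Degree Polynomials Over Fields of Nearly Quadratic Size}
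\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $\eta>0$, we give an explicit pseudorandom generator with seed length $O(d\log n+\log q)$ for $n$-variate polynomials of degree at most $d$ over any finite field of size $q\ge Cd^{2+\eta}$. The error can be any fixed inverse polynomial in $d$, and the characteristic is arbitrary. Dwivedi, Guo and Volk (RANDOM 2024) obtained this seed length over fields of size exponential in $d$. The best previous field size, due to Cohen and Goldgraber (2026), was $(d\log d)^4/\eps^2$ for error $\eps$.

Earlier generators preserve the irreducibility or indecomposability of a polynomial. Ours preserve the first few cohomology groups of its exponential sums. The main tool is a vanishing theorem of Chevalley--Warning type, proved with Dwork's $p$-adic method.
\end{abstract}

\section{Introduction}
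\label{sec:intro}

A \emph{pseudorandom generator} (PRG) turns a short random seed into a long string on which every test from a given class behaves almost as it does on a uniform string. In this paper the tests are the $n$-variate polynomials of degree at most $d$ over $\FF_q$. Any PRG for this class with error $\eps$ has seed length $\Omega(d\log(n/d)+\log q+\log(1/\eps))$ \cite{ABK08}. Following the literature, we call seed length $O(d\log n+\log q)$ \emph{optimal}, and we ask over which fields it can be achieved explicitly.

For $d=1$ the problem is solved by small-bias generators, such as the powering generator of \cite{AGHP92}. Bogdanov and Viola \cite{BV10} proposed to handle higher degrees by adding independent copies of a small-bias generator. After work of Lovett \cite{Lov09}, Viola \cite{Vio09} showed that $d$ copies suffice over every field, with seed length $O(d\log n+d2^d\log(q/\eps))$. Over $\FF_2$, the exponential dependence on $d$ was recently removed. For constant error, Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV26} obtained seed length $\widetilde O(d^2\log^2 n)$, and Cohen \cite{Coh26} obtained $O(d^4\log n)$ and $\widetilde O(d^3\log n)$.

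Shorter seeds are known over large fields. Bogdanov \cite{Bog05} restricted the polynomial to a pseudorandom plane and applied the Weil bound. Derksen and Viola \cite{DV22} reached seed length $O(d\log(dn)+\log q)$ by preserving the \emph{indecomposability} of the polynomial, over fields whose size grows with $n$. Dwivedi, Guo and Volk \cite{DGV24} obtained the optimal seed length with a field size independent of $n$, namely $q\ge C(d2^d/\eps+d^4/\eps^2)$, in characteristic greater than $d(d-1)$. Cohen and Goldgraber \cite{CG26}, extending their earlier work with Doron, improved this to $q\ge C(d\log d)^4/\eps^2$ in every characteristic.

All of these large-field generators need $q\ge d^4/\eps^2$ for the same reason. They show that a polynomial is nearly equidistributed by counting points on curves of degree $d$, and the relative error in that count is $d^2/\sqrt q$.

\subsection{Our Results}
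\label{sec:results}

We lower the exponent of $d$ from $4$ to $2+\eta$. Moreover, the field size becomes a sum of a term in $d$ and a term in $\eps$, instead of a product.

\begin{thm}\label{thm:main}
For every $\eta\in(0,1)$ there is a constant $C$ with the following property. Let $n\ge2$, $d\ge1$ and $\eps\in(0,1)$, and let $\FF_q$ be any finite field with
\[
q\ \ge\ C\,(d^{2+\eta}+\eps^{-\eta}).
\]
Then there is an explicit PRG for $n$-variate polynomials of degree at most $d$ over $\FF_q$ with error $\eps$ and seed length $O(d\log(n/\eps)+\log q)$. The seed length is $O(d\log n+\log q)$ if $\eps\ge(nd)^{-O(1)}$, and also if $q\ge\eps^{-2-\eta}$. The implied constants depend on $\eta$.
\end{thm}

When $q$ is large enough for \cite{CG26} to apply, the theorem simply uses their generator. For all smaller $q$, the construction and its analysis are independent of theirs. The table gives the comparison up to constant factors.

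\begin{center}
\begin{tabular}{l|c|c|c}
 & \textbf{Seed Length} & \textbf{Field Size} & \textbf{Characteristic}\\ \hline
\cite{Vio09} & $d\log n+d2^d\log(q/\eps)$ & any & any\\
\cite{Bog05}+\cite{GX14} & $d^4\log n+\log q$ & $d^6/\eps^2$ & any\\
\cite{DV22} & $d\log(dn)+\log q$ & $d^4n^{0.001}/\eps^2$ & any\\
\cite{DGV24} & $d\log n+\log q$ & $d2^d/\eps+d^4/\eps^2$ & $>d(d-1)$\\
\cite{CG26} & $d\log n+\log q$ & $(d\log d)^4/\eps^2$ & any\\
Theorem~\ref{thm:main} & $d\log n+\log q$ & $d^{2+\eta}+\eps^{-2-\eta}$ & any\\
Theorem~\ref{thm:main} & $d\log(n/\eps)+\log q$ & $d^{2+\eta}+\eps^{-\eta}$ & any
\end{tabular}
\end{center}

One of our two generators is a sum of small-bias generators. For $Q=q^r$, the \emph{powering generator} over $\FF_Q$ maps $(w,y)\in\FF_Q^2$ to $(\Tr_{\FF_Q/\FF_q}(wy^i))_{0\le i<n}$.

\begin{thm}\label{thm:sum}
Let $k\ge1$ and $q\ge(18d)^2$. There is a power $Q$ of $q$ with
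\[
\log Q=O(\log n+k\log q+k^2d+kd\log d)
\]
such that the sum of $24d(k+3)(k+4)$ independent copies of the powering generator over $\FF_Q$ fools $n$-variate polynomials of degree at most $d$ over $\FF_q$ with error $4\sqrt q\,(9d/\sqrt q)^k$. The implied constant is absolute.
\end{thm}

Taking $k=O(\log(q/\eps))$ gives any desired error over any field of size at least $(18d)^2$. The $2^d$ term in Viola's seed length is then replaced by a polynomial in $d$ and $\log(q/\eps)$.

\subsection{Proof Techniques}
\label{sec:technique}

We do not prove that any polynomial is equidistributed. Instead, we compare the exponential sums of $f$ with those of $f\circ\lambda$, where $\lambda$ is the generator. The normalized exponential sum of $f$ is an alternating sum of traces on cohomology groups $H^0,H^1,\dots$, and the contribution of $H^i$ is at most $(9d/\sqrt q)^i$, whatever the number of variables. So if $\lambda$ preserves $H^i$ for all $i<k$, the two sums differ by roughly $(9d/\sqrt q)^k$. For $q\ge d^{2+\eta}$, a constant $k$ is enough. The task is to preserve these groups with a short seed.

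The first step, in Section~\ref{sec:cube}, is to show that $H^i$ behaves like a polynomial of degree $O(di)$ in the following sense. Given more than $16d(i+1)$ disjoint groups of variables, $H^i$ can be recovered from the restrictions in which at least one group is set to zero, provided the lower cohomology of these restrictions is constant. The obstruction is a differential form that involves every group, and therefore has large degree. Dwork's estimate then forces a Frobenius eigenvalue to have negative $p$-adic valuation, which is impossible. This is the mechanism behind the Ax--Katz theorem \cite{Kat71,AS89}. Wan and Zhang \cite{WZ22} used it to bound the valuations on individual cohomology groups.

The second step, in Section~\ref{sec:stab}, concerns sums $\sum_{j=1}^s w_jM(y_j)$, where $M$ is a vector of distinct monomials. Sums of this kind were used by Derksen and Viola \cite{DV22} to preserve indecomposability. They clearly preserve $H^i$ when $s$ is huge. If there were an extra cohomology class for some $s\gg k^2d$, we could symmetrize it and glue copies of it to get an extra class for $s+1$, then for $s+2$, and so on. Hence $s=O(k^2d)$ suffices. This argument is modelled on the theory of FI-modules \cite{CEF15}.

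It remains to make the field size independent of $n$. If $\log n\le d^2$, we use a low-degree $M$ to divide the number of variables by $q$, and repeat. For larger $n$ the errors would accumulate, so we instead fix the $y_j$ at random in an extension field. Union bounds over $2^{O(d)}$ events appear in \cite{DGV24}, and \cite{CG26} used extension fields to pay for them. The difficulty in our setting is that an $\FF_q$-rational subspace containing $M(y_j)$ also contains its conjugates, which depend on $y_j$. A second application of the first step reduces this to subspaces in which only a few of the points are accompanied by their conjugates.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation.}
Logarithms are to base $2$, and $[m]=\{1,\dots,m\}$. The characteristic is $p$, and $\ord$ is the $p$-adic valuation with $\ord p=1$. We write $\Aff^N$ for affine space and $\mathbf U_S$ for the uniform distribution on $S$. Throughout,
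\[
\rho_i=16d(i+1),\qquad s_k=3(\rho_0+\dots+\rho_k)=24d(k+1)(k+2).
\]

\paragraph{Pseudorandom Generators.}
\begin{defn}
A map $G:S\to\FF_q^n$ is a \emph{PRG with error $\eps$} for degree $d$ if, for every polynomial $f$ of degree at most $d$, the statistical distance between $f(G(\mathbf U_S))$ and $f(\mathbf U_{\FF_q^n})$ is at most $\eps$. Its \emph{seed length} is $\log|S|$. It is \emph{explicit} if it is computable in time polynomial in $n$, $d$, $1/\eps$ and $\log q$.
\end{defn}

Fix a nontrivial additive character $\chi$ of $\FF_p$. For a polynomial $g$ in $N$ variables over $\FF_q$, put
\[
\bias_r(g)=\EE_{x\in\FF_{q^r}^N}\,\chi(\Tr_{\FF_{q^r}/\FF_p}g(x)),\qquad \bias(g)=\bias_1(g).
\]
We say that $G$ has \emph{character error} $\delta$ if $|\EE\,\chi(\Tr f(G(\mathbf U_S)))-\bias(f)|\le\delta$ for all $f$ of degree at most $d$. Apply this to the scalar multiples of $f$ and use Cauchy--Schwarz and Parseval's identity. It follows that such a $G$ is a PRG with error $\frac12\sqrt q\,\delta$.

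We use the following theorem only for large $q$.

\begin{thm}[{\cite[Theorem~1.1]{CG26}}]\label{thm:CG}
There is an absolute constant $C_0$ such that, whenever $q\ge C_0(d\log(2d))^4/\eps^2$, there is an explicit PRG for degree $d$ with error $\eps$ and seed length $O(d\log n+\log q)$.
\end{thm}

\paragraph{Cohomology of Exponential Sums.}
Let $\pi^{p-1}=-p$, with $\pi$ chosen to match $\chi$. Let $\kappa$ be a field with $p^a$ elements, and let $K$ be the unramified extension of $\QQ_p(\pi)$ with residue field $\kappa$. For a regular function $g$ on a smooth quasi-projective $\kappa$-variety $X$, let $H^i(X,g)$ be the rigid cohomology of $X$ with coefficients in the pullback $\mathcal L_g$ of Dwork's isocrystal \cite{Ber84}. Write $h^i(X,g)$ for its dimension over $K$. A morphism $\lambda:X'\to X$ induces a map $\lambda^*:H^i(X,g)\to H^i(X',g\circ\lambda)$, which commutes with the Frobenius $\Phi$. Enlarging $\kappa$ only extends scalars, and we do so freely. We fix isomorphisms $\overline\QQ_p\cong\mathbb C\cong\overline\QQ_\ell$ for some prime $\ell\ne p$.

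The space $H^i(X,g)$ is a direct summand of the rigid cohomology of the smooth variety $z^p-z=g$ over $X$. The first two items below are thus special cases of results for constant coefficients.

\begin{fact}\label{fact:rigid}
\begin{enumerate}
\item \cite{Ber97} The space $H^i(X,g)$ is finite-dimensional. Pullback to a Zariski-locally trivial bundle of affine spaces over $X$ is an isomorphism. Removing a closed subset of codimension at least $c$ does not change $H^i$ for $i\le2c-2$.
\item \cite{CLS99,Chi98} Every eigenvalue $\gamma$ of $\Phi$ on $H^i(X,g)$ satisfies $\ord\gamma\ge0$ and $|\gamma|\ge|\kappa|^{i/2}$.
\item \cite{Ber84} If $\kappa=\FF_q$, then $\bias_r(g)=\sum_i(-1)^i\Tr(\Phi^{-r}\mid H^i(\Aff^N,g))$.
\end{enumerate}
\end{fact}

\begin{defn}
A polynomial map $\lambda:\Aff^N\to\Aff^n$ is \emph{$k$-connected for $f$} if $\lambda^*:H^i(\Aff^n,f)\to H^i(\Aff^N,f\circ\lambda)$ is bijective for $i<k$ and injective for $i=k$.
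\end{defn}

The next lemma is the only place where $\ell$-adic cohomology is used.

\begin{lem}\label{lem:numerical}
Let $\lambda$ and $f$ be defined over $\FF_q$, and let $\lambda$ be $k$-connected for $f$. Suppose that $f$ and $f\circ\lambda$ have degree at most $D$, where $1\le D\le\sqrt q/18$. Then
\[
|\bias(f\circ\lambda)-\bias(f)|\le6\,(9D/\sqrt q)^k.
\]
\end{lem}

\begin{proof}
Let $g$ be $f$ or $f\circ\lambda$. By Fact~\ref{fact:rigid}(3), $\bias_r(g)=\sum_\gamma\mu_g(\gamma)\gamma^{-r}$, where $\mu_g(\gamma)$ is the alternating sum of the multiplicities of $\gamma$ in the groups $H^i$. By Fact~\ref{fact:rigid}(2), only degrees $i<k$ contribute when $|\gamma|<q^{k/2}$. So $\mu_f$ and $\mu_{f\circ\lambda}$ agree in that range.

The sequences $(\gamma^{-r})_{r\ge1}$ are linearly independent, so $\mu_g$ is determined by the numbers $\bias_r(g)$. We may therefore compute it from the $\ell$-adic cohomology of the Artin--Schreier sheaf of $g$, for which the same trace formula and the bound $|\gamma|\ge q^{i/2}$ hold \cite{Del80}. Let $b_i$ be the $i$-th $\ell$-adic Betti number. Clearly $b_0\le1$.

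Deligne's weak Lefschetz theorem \cite[Corollary~3.4.1]{Kat93} says that restricting a lisse sheaf on $\Aff^{N'}$ to a general hyperplane is injective on $H^i$ for $i<N'$. So $b_i$ is at most the $i$-th Betti number of a polynomial of degree at most $D$ on $\Aff^i$. The Betti numbers of such a polynomial sum to at most $3(D+2)^i$, by \cite{Kat01} and Poincar\'e duality (see \cite{WZ25} for sharper bounds). Hence $b_i\le(9D)^i$, and
\[
\sum_{|\gamma|\ge q^{k/2}}\frac{|\mu_g(\gamma)|}{|\gamma|}\ \le\ \sum_{i<k}(9D)^iq^{-k/2}+\sum_{i\ge k}(9D)^iq^{-i/2}\ \le\ 3\,(9D/\sqrt q)^k .
\]
Adding the bounds for $f$ and $f\circ\lambda$ proves the lemma.
\end{proof}

\paragraph{Families.}
To let $g$ vary with parameters, we use the $p$-adic six-functor formalism of Caro and Abe \cite{AC18}, \cite[\S\S1.1, 1.3, 1.5]{Abe18}. For its comparison with rigid cohomology, see \cite{Abe14,AL22}. It attaches a triangulated category $D(T)$ to each quasi-projective variety $T$. Let $T=\Aff^t$. For $\cK\in D(T)$ and a point $\iota:y\to T$, put $\cK_y=\iota^!\cK[2t]$. We ignore Tate twists. For a polynomial $g$ on $\Aff^N\times T$, let $\cK_g\in D(T)$ be the direct image of $\mathcal L_g$.

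Items 1--3 below are base change, generic smoothness and localization in this formalism. For item 4, see \cite{Cre92,Ked07}.

\begin{fact}\label{fact:family}
\begin{enumerate}
\item We have $H^i(T,\cK_g)=H^i(\Aff^N\times T,g)$ and $H^i((\cK_g)_y)=H^i(\Aff^N,g(\cdot,y))$. A polynomial map over $T$ that pulls $g$ back to $g'$ induces, functorially, a morphism $\cK_g\to\cK_{g'}$ compatible with these identifications. The formation of $\cK_g$ commutes with pullback along coordinate projections $T'\to T$.
\item For every $\cK\in D(T)$ there is a dense open $U\subseteq T$ on which its cohomology objects $\cH^i$ are overconvergent isocrystals. The fiber of $\cH^i$ at $y\in U$ is $H^i(\cK_y)$. There is a spectral sequence $H^j(U,\cH^i)\Rightarrow H^{i+j}(U,\cK)$, with $j\ge0$.
\item If $T=\Aff^1$ and $U=T\setminus\Sigma$ with $\Sigma$ finite, there are exact sequences
\[
H^{i+1}(U,\cK)\to\bigoplus_{y\in\Sigma}H^i(\cK_y)\to H^{i+2}(\Aff^1,\cK).
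\]
\item Let $U$ be a nonempty open subset of an affine space. Overconvergent isocrystals on $U$ form an abelian category, on which taking the fiber at a point is exact and faithful. A subobject of a constant isocrystal is constant. The space $H^0(U,\cE)$ of horizontal sections injects into every fiber of $\cE$. It is unchanged by shrinking $U$ or by pulling back to $U\times\Aff^1$.
\end{enumerate}
\end{fact}

Readers who know $\ell$-adic cohomology may think of isocrystals as local systems. We say that a property holds for \emph{general} $y$ if it holds on a dense open set.

\section{Restrictions to Coordinate Subspaces}
\label{sec:cube}

In this section, $g$ is a polynomial over $\kappa$ in variables $x=(w,z)$. It has total degree at most $d$ in $w$, and total degree at most $E$ in $z$, where $E\ge1$. Fix $m\ge0$ disjoint groups $w_1,\dots,w_m$ among the variables $w$. For $A\subseteq[m]$, let $X_A$ be the subspace on which the groups $w_j$ with $j\notin A$ vanish.

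We recall Dwork's description of the cohomology \cite{Dwo62,Mon71,Ber84}. Let $\hat g=\sum_u\hat g_ux^u$ be the Teichm\"uller lift of $g$. Then $H^*(X_{[m]},g)$ is the cohomology of the complex $\Omega_{[m]}$ of overconvergent forms
\[
\sum_{I,u}c_{I,u}\,x^u\frac{dx_I}{x_I}\qquad(c_{I,u}\in K,\quad u_l\ge1\text{ for }l\in I),
\]
with differential $\xi\mapsto d\xi+\pi\,d\hat g\wedge\xi$. Let $\Omega_A$ be the corresponding complex on $X_A$.

Say that an exponent $u$ \emph{touches} $j$ if it is positive on some variable of $w_j$. Let $\Omega_\rel\subseteq\Omega_{[m]}$ be the subcomplex of forms whose exponents touch every $j\in[m]$. Restriction maps with alternating signs give an exact sequence of complexes
\begin{equation}\label{eq:cech}
0\to\Omega_\rel\to\Omega_{[m]}\to\bigoplus_{|A|=m-1}\Omega_A\to\dots\to\Omega_\emptyset\to0 .
\end{equation}
Indeed, an exponent that touches exactly the set $B$ occurs in $\Omega_A$ if and only if $B\subseteq A$. For $B\ne[m]$, these exponents therefore contribute the augmented cochain complex of a simplex, which is exact.

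\begin{lem}\label{lem:dwork}
The dimension of $H^i(\Omega_\rel)$ is at most twice the number of pairs $(I,u)$ such that $|I|=i$, the exponent $u$ touches every group, and $u$ has degree at most $16di$ in $w$ and at most $16Ei$ in $z$.
\end{lem}

\begin{proof}
Give an exponent the weight $\omega(u)=|u_w|/(2d)+|u_z|/(2E)$. Every monomial of $g$ has weight at most $1$. Let $\nu_0$ be the number of basis $i$-forms of $\Omega_\rel$ with $\omega(u)\le8i$. It suffices to show that $\dim_KH^i(\Omega_\rel)\le2\nu_0$.

Put $c=(p-1)/p^2$. The coefficient of $t^j$ in Dwork's series $\theta(t)=\exp(\pi(t-t^p))$ has valuation at least $cj$. Hence $F=\prod_u\theta(\hat g_ux^u)=\sum_uF_ux^u$ satisfies $\ord F_u\ge c\,\omega(u)$. Let $K_0=\QQ_p(\pi)$, so that $[K:K_0]=a$, and let $\sigma$ be the Frobenius automorphism of $K/K_0$. The $p$-power Frobenius $\phi$ and Dwork's operator $\alpha$ act on $i$-forms by
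\[
\phi\Big(\gamma x^v\frac{dx_I}{x_I}\Big)=p^i\sigma(\gamma)F^{-1}x^{pv}\frac{dx_I}{x_I},\qquad
\alpha\Big(\gamma x^v\frac{dx_I}{x_I}\Big)=p^{-i}\sum_u\sigma^{-1}(\gamma F_{pu-v})\,x^u\frac{dx_I}{x_I}.
\]
These are $K_0$-linear chain maps, $\alpha\phi$ is the identity, and $\phi^a$ induces $\Phi$. Both preserve $\Omega_\rel$, because $F_{pu-v}\ne0$ implies $pu\ge v$ coordinatewise.

\emph{Eigenvalues on cohomology.} The sequence \eqref{eq:cech} commutes with $\phi$. By Fact~\ref{fact:rigid}, the space $H^i(\Omega_\rel)$ is therefore finite-dimensional, and the eigenvalues of $\phi$ on it have valuation at least $0$. On this space $\alpha=\phi^{-1}$. So it is annihilated by $P(\alpha)$ for some $P\in K_0[t]$ whose roots all have valuation at most $0$.

\emph{Eigenvalues on forms.} For $0<b\le c$, let $B(b)\subseteq\Omega_\rel$ be the complex of Banach spaces defined by the condition $\ord c_{I,u}-b\,\omega(u)\to\infty$. The union of these complexes is $\Omega_\rel$. Write $\alpha$ on $i$-forms as a matrix over $K_0$, using an integral basis of $K/K_0$, and normalize the monomials to have norm $1$ in $B(b)$. An entry in row $u$ and column $v$ has valuation at least
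\[
c\,\omega(pu-v)+b\,\omega(v)-b\,\omega(u)-i\ \ge\ b(p-1)\,\omega(u)-i .
\]
So $\alpha$ is completely continuous on $B(b)$. Its principal minors, and hence $\det(1-t\alpha)$, do not depend on $b$. Take $b=c$ and note that $c(p-1)\ge1/4$. Then the coefficient of $t^\nu$ in $\det(1-t\alpha)$ has valuation at least the sum of the $\nu$ smallest of the numbers $\omega(u)/4-i$, where each basis form is counted $a$ times.

All of these numbers are at least $-i$, and all but $a\nu_0$ of them exceed $i$. So the sum is positive when $\nu>2a\nu_0$. Now let $\nu$ be the number of reciprocal roots of $\det(1-t\alpha)$ of valuation at most $0$. The coefficient of $t^\nu$ has valuation at most $0$, and hence $\nu\le2a\nu_0$.

\emph{Conclusion.} By Serre's Riesz theory \cite{Ser62}, $B(b)=B'\oplus B''$ as complexes, where $B'$ is the finite-dimensional part on which $\alpha$ has eigenvalues of valuation at most $0$. The operator $P(\alpha)$ is invertible on $B''$. In degree $i$, the space $B'$ has dimension $\nu$ over $K_0$. These spaces are nested as $b$ varies, so they all coincide.

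A closed $i$-form in $B''$ equals $P(\alpha)\xi$ for a closed form $\xi\in B''$, so its class in $H^i(\Omega_\rel)$ is zero. Every class is thus represented in $B'$, and $a\dim_KH^i(\Omega_\rel)\le\nu\le2a\nu_0$.
\end{proof}

\begin{cor}\label{cor:dwork}
\begin{enumerate}
\item If $m>16di$, then $H^i(\Omega_\rel)=0$.
\item If $w$ consists of at most $N$ variables and $z$ of at most one, then
\[
h^i(X_{[m]},g)\le2(16Ei+1)(N+1)^{17di}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
An exponent that touches all $m$ groups has degree at least $m$ in $w$, which gives the first claim. For the second, apply the lemma with no groups. There are at most $(N+1)^i$ choices of $I$, at most $(N+1)^{16di}$ choices of $u_w$, and at most $16Ei+1$ choices of $u_z$.
\end{proof}

Write $V^i(A)=H^i(X_A,g)$. By $\lim_{A\subsetneq[m]}V^i(A)$ we mean the space of families $(c_A)_{A\subsetneq[m]}$ that are compatible under restriction.

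\begin{lem}[Cube lemma]\label{lem:cube}
Let $m>\rho_i$. Suppose that the restriction $V^j(A)\to V^j(\emptyset)$ is bijective for all $j<i$ and all $A\subsetneq[m]$. Then the map
\[
V^i([m])\longrightarrow\lim_{A\subsetneq[m]}V^i(A)
\]
is bijective. If a space $H$ embeds compatibly in every $V^i(A)$, the same holds for the quotients $V^i(A)/H$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor:dwork}, $\Omega_\rel$ has no cohomology in degrees $i$ and $i+1$. So $V^i([m])=H^i(\Omega_{[m]}/\Omega_\rel)$. The sequence \eqref{eq:cech} gives a spectral sequence
\[
E_1^{l,j}=\bigoplus_{|A|=m-1-l}V^j(A)\ \Rightarrow\ H^{l+j}(\Omega_{[m]}/\Omega_\rel),\qquad 0\le l\le m-1.
\]
For $j<i$, row $j$ is the cochain complex of a simplex with constant coefficients, so $E_2^{l,j}=0$ for $l>0$. Hence the abutment in degree $i$ is $E_2^{0,i}$, which is the stated limit. The last claim follows because the cochain complex of a simplex with coefficients in $H$ has zeroth cohomology $H$ and no first cohomology.
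\end{proof}

\section{Stabilization}
\label{sec:stab}

We now show that $s_k$ summands preserve the cohomology up to degree $k$. We do this first with the $y_j$ as variables, and then with the $y_j$ as fixed parameters. Both proofs rest on the following lemma.

\begin{lem}[Gluing lemma]\label{lem:glue}
Let $\Gamma$ be a contravariant functor from sets of size at most $L$, with injections as morphisms, to vector spaces over a field of characteristic zero. Suppose that $\Gamma([L])=0$, and that $\Gamma(A)\to\lim_{A'\subsetneq A}\Gamma(A')$ is surjective whenever $|A|>\rho$. Then $\Gamma(A)\to\Gamma(\emptyset)$ is zero whenever $|A|\ge\rho$.
\end{lem}

\begin{proof}
Let $\rho\le t<L$, and let $c\in\Gamma([t])$ have image $c_0\in\Gamma(\emptyset)$. Averaging $c$ over the permutations of $[t]$ does not change $c_0$, so assume that $c$ is invariant. For $A'\subsetneq[t+1]$, let $c_{A'}$ be the pullback of $c$ along any injection $A'\to[t]$. By invariance, $c_{A'}$ does not depend on the injection. The $c_{A'}$ are therefore compatible, and they come from an element of $\Gamma([t+1])$ with image $c_0$. Repeating this shows that $c_0$ is in the image of $\Gamma([L])=0$.
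\end{proof}

\paragraph{Variable Points.}

\begin{prop}\label{prop:total}
Let $M:\Aff^m\to\Aff^N$ be a polynomial map with linearly independent coordinates. Let $f$ have degree at most $d$ on $\Aff^{N\nu}=\Aff^N\otimes\Aff^\nu$. For a finite set $J$, define
\[
\lambda_J:(\Aff^\nu\times\Aff^m)^J\to\Aff^{N\nu},\qquad (w_j,y_j)_{j\in J}\mapsto\sum_{j\in J}M(y_j)\otimes w_j .
\]
If $|J|\ge s_k$, then $\lambda_J$ is $k$-connected for $f$.
\end{prop}

\begin{proof}
Let $H^i=H^i(\Aff^{N\nu},f)$, and let $V^i(J)$ be the cohomology of $f\circ\lambda_J$. An injection $J'\to J$ gives a map $V^i(J)\to V^i(J')$, by setting the remaining blocks to zero. These maps are compatible with the maps from $H^i$.

We first check that $H^i\to V^i(J)$ is bijective when $|J|$ is large. Let $Z\subseteq(\Aff^m)^J$ be the closed set where the vectors $M(y_j)$ fail to span $\Aff^N$. A fixed nonzero linear form vanishes on $M(y_j)$ only along a hypersurface, so $Z$ has codimension at least $|J|-N+1$. Away from $Z$, the map $(w,y)\mapsto(\lambda_J(w,y),y)$ is a bundle of affine spaces. The claim now follows from Fact~\ref{fact:rigid}(1).

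Next, suppose that $H^j\to V^j(J)$ is bijective for all $j<i$ and all $|J|\ge t$. Put $\rho=\rho_i$. We show that $H^i\to V^i(J)$ is bijective for $|J|\ge t+3\rho$. Starting from $i=t=0$, this proves the proposition by induction. We drop the superscript $i$.

Let $J_0\subseteq J$ with $|J_0|\ge t$ and $|J\setminus J_0|>\rho$. Apply Lemma~\ref{lem:cube} to the groups $w_j$ for $j\in J\setminus J_0$, with all other variables in the role of $z$. Once $w_j=0$, the polynomial does not depend on $y_j$, so setting $y_j=0$ as well does not change the cohomology. We obtain
\begin{equation}\label{eq:limit}
V(J)\ \cong\lim_{J_0\subseteq J'\subsetneq J}V(J').
\end{equation}
Iterating \eqref{eq:limit} gives, whenever $|J\setminus J_0|\ge\rho$, an injection
\begin{equation}\label{eq:inject}
V(J)\ \hookrightarrow\prod_{A\subseteq J\setminus J_0,\ |A|=\rho}V(J_0\cup A).
\end{equation}

\emph{Injectivity.} By symmetry, the kernel of $H\to V(J)$ depends only on $|J|$. By \eqref{eq:inject} with $|J_0|=t$, it is the same for all $|J|\ge t+\rho$. It is zero for large $|J|$, and hence for all $|J|\ge t+\rho$.

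\emph{Surjectivity.} For $|J|\ge t+\rho$, put $W(J)=V(J)/H$. By the last part of Lemma~\ref{lem:cube}, both \eqref{eq:limit} and \eqref{eq:inject} hold for $W$ when $|J_0|\ge t+\rho$. Let $|J|\ge t+3\rho$, and choose $J_0\subseteq J$ of size $t+\rho$. Let $J_1=J_0\cup A$ be any of the sets in \eqref{eq:inject}. The functor $\Gamma(A')=W(J_1\sqcup A')$ vanishes on large sets and satisfies the hypothesis of Lemma~\ref{lem:glue}. As $|J\setminus J_1|\ge\rho$, the map $W(J)\to W(J_1)$ is zero. So $W(J)=0$ by \eqref{eq:inject}.
\end{proof}

\paragraph{Fixed Points.}
For the rest of this section, $f$ has degree at most $d$ on $\Aff^n$, and $M(y)=(1,y,\dots,y^{n-1})$. Given a linear map $\beta:\Aff^b\to\Aff^n$ and a tuple $y\in\overline\FF_p^{\,J}$, define the linear map
\begin{equation}\label{eq:lambda}
\lambda_y:\Aff^b\times\Aff^J\to\Aff^n,\qquad(v,w)\mapsto\beta(v)+\sum_{j\in J}w_jM(y_j).
\end{equation}

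\begin{prop}\label{prop:generic}
For every $\beta$, if $|J|\ge s_k$, then $\lambda_y$ is $k$-connected for $f$ for general $y$.
\end{prop}

\begin{proof}
We repeat the preceding induction with isocrystals in place of vector spaces. Fix $L\ge\max(n,|J|)$, and consider only index sets of size at most $L$. By Fact~\ref{fact:family}, for each such set $J$ there are a dense open $U_J\subseteq\Aff^J$ and isocrystals $\cV^i_J$ on $U_J$ whose fiber at $y$ is the cohomology of $f\circ\lambda_y$. After shrinking, we may assume that every injection $J'\to J$ projects $U_J$ into $U_{J'}$.

Setting variables $w_j$ to zero gives morphisms $\cV^i_J\to\pr^*\cV^i_{J'}$. They are compatible with the morphisms from the constant isocrystal with fiber $H^i=H^i(\Aff^n,f)$. If $|J|\ge n$, then $\lambda_y$ is surjective for general $y$, so $H^i\to\cV^i_J$ is an isomorphism.

Suppose that $H^j\to\cV^j_J$ is an isomorphism for all $j<i$ and $|J|\ge t$. Put $\rho=\rho_i$ and drop the superscript $i$. Lemma~\ref{lem:cube} applies to each fiber, so \eqref{eq:limit} and \eqref{eq:inject} hold for the $\cV_J$, with all terms pulled back to $U_J$.

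The kernel of $H\to\cV_J$ is a subobject of a constant isocrystal. It is therefore given by a subspace of $H$ that does not depend on $y$. As before, this subspace is the same for all $|J|\ge t+\rho$, and hence is zero. For such $J$, let $\cW_J=\cV_J/H$. Then \eqref{eq:limit} and \eqref{eq:inject} hold for $\cW$ when $|J_0|\ge t+\rho$.

Suppose for a contradiction that $\cW_J\ne0$ for some $|J|\ge t+3\rho$. Let $\cE\subseteq\cW_J$ be a nonzero subobject of minimal rank. By \eqref{eq:inject}, there is $J_1\subseteq J$ of size $t+2\rho$ such that $\cE\to\pr^*\cW_{J_1}$ is nonzero. By minimality, this morphism is injective.

Choose $a\in U_{J_1}$ such that all the slices $U^a_{A'}=U_{J_1\sqcup A'}\cap(\{a\}\times\Aff^{A'})$, for $|A'|\le L-|J_1|$, are nonempty. Define
\[
\Gamma(A')=H^0\big(U^a_{A'},\,\cW_{J_1\sqcup A'}\big).
\]
For $A''\subseteq A'$, Fact~\ref{fact:family}(4) identifies the horizontal sections of $\pr^*\cW_{J_1\sqcup A''}$ on $U^a_{A'}$ with $\Gamma(A'')$. So $\Gamma$ is a contravariant functor. Since $H^0$ is left exact, \eqref{eq:limit} gives $\Gamma(A')=\lim_{A''\subsetneq A'}\Gamma(A'')$ for $|A'|>\rho$. Also $\Gamma(A')=0$ when $|A'|=L-|J_1|$. By Lemma~\ref{lem:glue}, the map $\Gamma(J\setminus J_1)\to\Gamma(\emptyset)$ is zero.

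On the slice $U^a_{J\setminus J_1}$, however, $\pr^*\cW_{J_1}$ is constant, and so is its nonzero subobject $\cE$. Thus $\cE$ has a nonzero horizontal section on this slice. That section is an element of $\Gamma(J\setminus J_1)$ with nonzero image in $\Gamma(\emptyset)$, a contradiction.
\end{proof}

\paragraph{Counting Exceptional Points.}
We need a quantitative form of Proposition~\ref{prop:generic}. In the next two lemmas, $k\ge1$, the integer $N$ satisfies $N\ge\max(b+|J|,s_{k+2})$, and
\[
\Delta=n\,N^{c_1kd},
\]
where $c_1$ is a sufficiently large absolute constant.

\begin{lem}\label{lem:line}
Let $|J|=1$. If $\lambda_y$ is $k$-connected for all but finitely many $y\in\overline\FF_p$, then there are at most $\Delta$ exceptions.
\end{lem}

\begin{proof}
Let $g(v,w,y)=f(\lambda_y(v,w))$. It has degree at most $d$ in $(v,w)$ and at most $dn$ in $y$. By Corollary~\ref{cor:dwork}(2), there is a number $h=nN^{O(kd)}$ that bounds the Betti numbers of $g$, and of every $g(\cdot,\cdot,y)$, in degrees at most $k+2$. It also bounds $h^i(\Aff^n,f)$ for $i\le k+2$. Indeed, by Proposition~\ref{prop:generic}, these groups inject into the cohomology of a degree-$d$ polynomial in $s_{k+2}$ variables.

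View $f$ as a constant family over $\Aff^1$, and let $\cR\in D(\Aff^1)$ be a cone of $\cK_f\to\cK_g$. Then $\lambda_y$ is $k$-connected if and only if $H^i(\cR_y)=0$ for $-1\le i<k$. The long exact sequences of the cone give
\[
\dim H^k(\cR_y)\le2h,\qquad \dim H^{i+2}(\Aff^1,\cR)\le2h\quad(i<k).
\]

Choose $U=\Aff^1\setminus\Sigma$ as in Fact~\ref{fact:family}(2). By hypothesis, the cohomology isocrystals $\cH^i$ of $\cR$ on $U$ vanish for $i<k$. So all the exceptional points lie in $\Sigma$. Moreover $H^i(U,\cR)=0$ for $i<k$, and $H^k(U,\cR)=H^0(U,\cH^k)$ has dimension at most $2h$. Fact~\ref{fact:family}(3) now gives
\[
\sum_{y\in\Sigma}\dim H^i(\cR_y)\le4h\qquad(-1\le i<k).
\]
There are therefore at most $4(k+1)h\le\Delta$ exceptions.
\end{proof}

\begin{lem}\label{lem:random}
Let $J=[t]$ with $t\ge s_k$, and let $y_1,\dots,y_t$ be independent and uniform in a finite field $\FF_Q\subseteq\overline\FF_p$. Then $\lambda_y$ is $k$-connected for $f$ with probability at least $1-t\Delta/Q$.
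\end{lem}

\begin{proof}
Call $y$ \emph{good} if $\lambda_y$ is $k$-connected. Call a prefix $(y_1,\dots,y_j)$ \emph{typical} if its general completion is good. By Fact~\ref{fact:family}(2), applied to a cone as above, the general completion of a prefix that is not typical is bad. The empty prefix is typical by Proposition~\ref{prop:generic}, and a typical prefix of length $t$ is good. So it suffices to show that a typical prefix of length $j<t$ has at most $\Delta$ extensions by one coordinate that are not typical.

Suppose that a finite set $Y$ of more than $\Delta$ values of $y_{j+1}$ gives such extensions. For each value in $Y$, a general suffix $(y_{j+2},\dots,y_t)$ makes $y$ bad. Since the prefix is typical, a general suffix also makes $y$ good for all but finitely many $y_{j+1}$. Choose one suffix that satisfies these finitely many conditions, and absorb all summands except the $(j+1)$-st into $\beta$. This contradicts Lemma~\ref{lem:line}.
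\end{proof}

\section{Proofs of the Main Theorems}
\label{sec:proofs}

We give two generators. The first has the desired seed length when $n$ is large compared with $d$, and the second handles the remaining values of $n$.

\begin{construction}\label{con:sum}
Let $S=s_{k+2}=24d(k+3)(k+4)$. Let $r$ be the least positive integer such that $Q=q^r$ satisfies
\begin{equation}\label{eq:Q}
Q\ \ge\ q^k\,2^S\,S\,n\,(rS)^{c_1kd}.
\end{equation}
Define $G_1:\FF_Q^S\times\FF_Q^S\to\FF_q^n$ by
\[
G_1(w,y)=\Big(\sum_{j=1}^S\Tr_{\FF_Q/\FF_q}(w_jy_j^i)\Big)_{0\le i<n}.
\]
\end{construction}

For fixed $y$, we view $G_1(\cdot,y)$ as a linear map $\Aff^{rS}\to\Aff^n$ over $\FF_q$, using a basis $e_1,\dots,e_r$ of $\FF_Q$.

\begin{lem}\label{lem:conjugates}
Let $f$ have degree at most $d$. With probability at least $1-q^{-k}$ over $y\in\FF_Q^S$, the map $G_1(\cdot,y)$ is $k$-connected for $f$.
\end{lem}

\begin{proof}
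The matrix $(e_l^{q^a})_{l,a}$ is invertible. So after a linear change of variables over $\FF_Q$, the map becomes
\[
\lambda(w)=\sum_{j=1}^S\sum_{a=0}^{r-1}w_{j,a}\,M(y_j^{q^a}),\qquad M(y)=(1,y,\dots,y^{n-1}).
\]
Take as the $j$-th group the variables $w_{j,1},\dots,w_{j,r-1}$, leaving out $w_{j,0}$. For $A\subseteq[S]$, let $\lambda_A$ be the restriction of $\lambda$ to $X_A$. Thus $\lambda_A$ uses all the conjugates of $y_j$ for $j\in A$, and only $y_j$ itself for $j\notin A$.

Let $|A|\le\rho_k$, and condition on $(y_j)_{j\in A}$. Then $\lambda_A$ has the form \eqref{eq:lambda} with a fixed $\beta$ and with $J=[S]\setminus A$. The points $y_j$ for $j\in J$ are still independent and uniform, and $|J|\ge S-\rho_k\ge s_k$. Apply Lemma~\ref{lem:random} with $N=rS$, and take a union bound over $A$. By \eqref{eq:Q}, with probability at least $1-q^{-k}$, every $\lambda_A$ with $|A|\le\rho_k$ is $k$-connected.

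Assume this event. We show by induction on $|A|$ that every $\lambda_A$ is $k$-connected. Let $|A|>\rho_k$ and $i<k$. For every $A'\subsetneq A$, the cohomology of $f\circ\lambda_{A'}$ in degrees below $k$ is identified with that of $f$. Lemma~\ref{lem:cube}, applied to the groups in $A$, therefore gives
\[
H^i(X_A,f\circ\lambda)\cong\lim_{A'\subsetneq A}H^i(\Aff^n,f)=H^i(\Aff^n,f).
\]
In degree $k$, the map $\lambda_A^*$ is injective because $\lambda_\emptyset^*$ factors through it. Taking $A=[S]$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
For fixed $y$, the polynomial $f(G_1(\cdot,y))$ has degree at most $d$ over $\FF_q$. By Lemmas~\ref{lem:conjugates} and~\ref{lem:numerical}, the character error of $G_1$ is at most
\[
6(9d/\sqrt q)^k+2q^{-k}\le8(9d/\sqrt q)^k.
\]
This gives the stated statistical error. To bound $Q$, note that $c_1kd\log r\le r/2+O(kd\log(2kd))$. So \eqref{eq:Q} holds once $r\log q$ exceeds a suitable constant times $\log n+k\log q+k^2d+kd\log d$.
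\end{proof}

The generator $G_1$ has seed length $2S\log Q$. It is computable in time polynomial in $n,d,k$ and $q$, using Shoup's algorithm \cite{Sho90} to construct $\FF_Q$.

\begin{construction}\label{con:iterate}
Let $s=s_k$, and let $e,m$ be positive integers with $e^m\ge sq$. Let $M:\Aff^m\to\Aff^{sq}$ consist of $sq$ distinct monomials of individual degree less than $e$. Put $T=\lceil\log_qn\rceil$ and $n_t=sq^{T-t}$ for $0\le t\le T$. For $1\le t\le T$ and $y\in(\FF_q^m)^s$, define the linear map
\[
\Lambda_t(y):\ \FF_q^{n_t}=\big(\FF_q^{q^{T-t}}\big)^s\to\FF_q^{sq}\otimes\FF_q^{q^{T-t}}=\FF_q^{n_{t-1}},\qquad w\mapsto\sum_{j=1}^sM(y_j)\otimes w_j .
\]
The generator $G_2$ takes $y^{(1)},\dots,y^{(T)}\in(\FF_q^m)^s$ and $w\in\FF_q^s$. It outputs the first $n$ coordinates of $\Lambda_1(y^{(1)})\cdots\Lambda_T(y^{(T)})\,w$.
\end{construction}

\begin{lem}\label{lem:iterate}
If $\sqrt q\ge18dme$, then $G_2$ has character error at most $6T(9dme/\sqrt q)^k$. Its seed length is $(Tm+1)s\log q$.
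\end{lem}

\begin{proof}
Regard $f$ as a polynomial in $n_0$ variables, and put $f_0=f$ and $f_t=f_{t-1}\circ\Lambda_t(y^{(t)})$. For fixed $y^{(1)},\dots,y^{(t-1)}$, the polynomial $f_{t-1}$ has degree at most $d$. By Proposition~\ref{prop:total}, the map $(w,y)\mapsto\Lambda_t(y)w$ is $k$-connected for $f_{t-1}$. Their composition has degree at most $d(1+m(e-1))\le dme$. By Lemma~\ref{lem:numerical},
\[
\big|\EE_{y^{(t)}}\bias(f_t)-\bias(f_{t-1})\big|\le6(9dme/\sqrt q)^k .
\]
Now average over $y^{(1)},\dots,y^{(t-1)}$ and sum over $t$. The seed consists of $Tms+s$ field elements.
\end{proof}

Together, the two generators cover all $n$.

\begin{thm}\label{thm:core}
For every $\eta\in(0,1)$ there is a constant $C$ such that, for all $n\ge2$ and $q\ge Cd^{2+\eta}$, there is a PRG for degree $d$ with error $q^{-1/\eta}$ and seed length $O(d\log n+d\log q)$. It is computable in time polynomial in $n$ and $q$.
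\end{thm}

\begin{proof}
Set
\[
e=\lceil q^{\eta/12}\rceil,\qquad m=\lceil24/\eta\rceil,\qquad k=\lceil(24/\eta)(3+1/\eta)\rceil .
\]
Since $d\le q^{1/(2+\eta)}$, we have $d/\sqrt q\le q^{-\eta/6}$. For $C$ large enough, it follows that
\[
9dme/\sqrt q\ \le\ 18m\,q^{-\eta/12}\ \le\ q^{-\eta/24}\ \le\ 1/2,
\]
and so $(9dme/\sqrt q)^k\le q^{-3-1/\eta}$. For $C$ large we also have $s_k\le q$, and hence $e^m\ge q^2\ge s_kq$.

If $\log n\le d^2$, use $G_2$. Here $T\le d^2\le q$, so by Lemma~\ref{lem:iterate} the error is at most $3q^{3/2}\cdot q^{-3-1/\eta}\le q^{-1/\eta}$. As $m$ and $k$ are constants, the seed length is $O(d\log n+d\log q)$.

If $\log n>d^2$, use $G_1$. By Theorem~\ref{thm:sum}, the error is at most $4\sqrt q\cdot q^{-3-1/\eta}\le q^{-1/\eta}$. The seed length is $O(d(\log n+\log q+d+d\log d))=O(d\log n+d\log q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
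If $q\ge C_0(d\log(2d))^4/\eps^2$, use Theorem~\ref{thm:CG}. Assume from now on that
\begin{equation}\label{eq:smallq}
q<C_0(d\log(2d))^4/\eps^2 .
\end{equation}
If $n\ge d$, use Theorem~\ref{thm:core}, whose error $q^{-1/\eta}$ is at most $\eps$. If $n<d$, use the identity map, which has seed length $n\log q$. By \eqref{eq:smallq}, both generators are explicit, and $\log q=O(\log(2d/\eps))$. Since $n\log d=O(d\log n)$ for $2\le n<d$, the seed length is $O(d\log(n/\eps))$ in both cases.

If $\eps\ge(nd)^{-O(1)}$, then $\log q=O(\log(nd))$, and the same computation gives seed length $O(d\log n)$. Finally, if $q\ge\eps^{-2-\eta}$, then \eqref{eq:smallq} gives $\eps^{-\eta}<C_0(d\log(2d))^4$, so we are again in that case.
\end{proof}

\section{Open Problems}
\label{sec:open}

The main question is whether the optimal seed length can be achieved over fields of size less than $d^2$. In that range the Weil bound is trivial even for one variable, and Lemma~\ref{lem:numerical} says nothing. Cohen and Goldgraber \cite{CG26} showed that reaching $q=d^\delta$ with $\delta<1$ in characteristic two would give seed length $O(d^{1/(1-\delta)}\log n)$ over $\FF_2$. We know of no such consequence for $d<q<d^2$.

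Two smaller gaps remain. Over fields of size $\Theta(d^2)$, Theorem~\ref{thm:sum} needs $k$ to grow, and its seed length is not optimal. Also, when $\eps$ is smaller than every inverse polynomial in $nd$ and $q<\eps^{-2}$, our seed length contains a term $d\log(1/\eps)$, whereas the lower bound has only $\log(1/\eps)$.

Finally, the results of Section~\ref{sec:cube} hold over every finite field, and the size of the field enters only when cohomology is converted into numerical estimates. It would be interesting to find an elementary analogue of the cube lemma that avoids this conversion.

\begin{thebibliography}{CHLLTV26}
\small
\bibitem[Abe14]{Abe14} T. Abe. Explicit calculation of Frobenius isomorphisms and Poincar\'e duality in the theory of arithmetic $\mathcal D$-modules. \emph{Rend. Semin. Mat. Univ. Padova} 131, 2014.
\bibitem[Abe18]{Abe18} T. Abe. Langlands correspondence for isocrystals and the existence of crystalline companions for curves. \emph{J. Amer. Math. Soc.} 31, 2018.
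\bibitem[ABK08]{ABK08} N. Alon, I. Ben-Eliezer and M. Krivelevich. Small sample spaces cannot fool low degree polynomials. \emph{RANDOM}, 2008.
\bibitem[AC18]{AC18} T. Abe and D. Caro. Theory of weights in $p$-adic cohomology. \emph{Amer. J. Math.} 140, 2018.
\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad and R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms} 3, 1992.
\bibitem[AL22]{AL22} T. Abe and C. Lazda. A comparison between compactly supported rigid and $\mathcal D$-module cohomology. arXiv:2208.10137.
\bibitem[AS89]{AS89} A. Adolphson and S. Sperber. Exponential sums and Newton polyhedra: cohomology and estimates. \emph{Ann. of Math.} 130, 1989.
\bibitem[Ber84]{Ber84} P. Berthelot. Cohomologie rigide et th\'eorie de Dwork: le cas des sommes exponentielles. \emph{Ast\'erisque} 119--120, 1984.
\bibitem[Ber97]{Ber97} P. Berthelot. Finitude et puret\'e cohomologique en cohomologie rigide. \emph{Invent. Math.} 128, 1997.
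\bibitem[Bog05]{Bog05} A. Bogdanov. Pseudorandom generators for low degree polynomials. \emph{STOC}, 2005.
\bibitem[BV10]{BV10} A. Bogdanov and E. Viola. Pseudorandom bits for polynomials. \emph{SIAM J. Comput.} 39, 2010.
\bibitem[CEF15]{CEF15} T. Church, J. Ellenberg and B. Farb. FI-modules and stability for representations of symmetric groups. \emph{Duke Math. J.} 164, 2015.
\bibitem[CG26]{CG26} G. Cohen and N. Goldgraber. Optimal PRGs for low-degree polynomials over polynomial-size fields. arXiv:2602.10030; ECCC TR26-016, revision of November 2026.
\bibitem[Chi98]{Chi98} B. Chiarellotto. Weights in rigid cohomology: applications to unipotent $F$-isocrystals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 31, 1998.
\bibitem[CHLLTV26]{CHLLTV26} E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal and E. Viola. Exponential correlation bounds for polynomials. arXiv:2609.28839.
\bibitem[CLS99]{CLS99} B. Chiarellotto and B. Le Stum. Pentes en cohomologie rigide et $F$-isocristaux unipotents. \emph{Manuscripta Math.} 100, 1999.
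\bibitem[Coh26]{Coh26} G. Cohen. ECCC report, 2026. Results as stated in \cite{CG26}.
\bibitem[Cre92]{Cre92} R. Crew. $F$-isocrystals and their monodromy groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 25, 1992.
\bibitem[Del80]{Del80} P. Deligne. La conjecture de Weil, II. \emph{Publ. Math. IH\'ES} 52, 1980.
\bibitem[DGV24]{DGV24} A. Dwivedi, Z. Guo and B. L. Volk. Optimal pseudorandom generators for low-degree polynomials over moderately large fields. \emph{RANDOM}, 2024.
\bibitem[DV22]{DV22} H. Derksen and E. Viola. Fooling polynomials using invariant theory. \emph{FOCS}, 2022.
\bibitem[Dwo62]{Dwo62} B. Dwork. On the zeta function of a hypersurface. \emph{Publ. Math. IH\'ES} 12, 1962.
\bibitem[GX14]{GX14} V. Guruswami and C. Xing. Hitting sets for low-degree polynomials with optimal density. \emph{CCC}, 2014.
\bibitem[Kat71]{Kat71} N. Katz. On a theorem of Ax. \emph{Amer. J. Math.} 93, 1971.
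\bibitem[Kat93]{Kat93} N. Katz. Affine cohomological transforms, perversity, and monodromy. \emph{J. Amer. Math. Soc.} 6, 1993.
\bibitem[Kat01]{Kat01} N. Katz. Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.} 7, 2001.
\bibitem[Ked07]{Ked07} K. Kedlaya. Semistable reduction for overconvergent $F$-isocrystals, I. \emph{Compos. Math.} 143, 2007.
\bibitem[Lov09]{Lov09} S. Lovett. Unconditional pseudorandom generators for low degree polynomials. \emph{Theory Comput.} 5, 2009.
\bibitem[Mon71]{Mon71} P. Monsky. Formal cohomology, III: fixed point theorems. \emph{Ann. of Math.} 93, 1971.
\bibitem[Ser62]{Ser62} J.-P. Serre. Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques. \emph{Publ. Math. IH\'ES} 12, 1962.
\bibitem[Sho90]{Sho90} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.
\bibitem[Vio09]{Vio09} E. Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Comput. Complexity} 18, 2009.
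\bibitem[WZ22]{WZ22} D. Wan and D. Zhang. Revisiting Dwork cohomology: visibility and divisibility of Frobenius eigenvalues in rigid cohomology. arXiv:2207.12633.
\bibitem[WZ25]{WZ25} D. Wan and D. Zhang. Betti number bounds for varieties and exponential sums. arXiv:2501.12623.
\end{thebibliography}

\end{document}
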